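\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Korevaar's Conjecture for the Fekete Points of a Smooth Surface}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The $N$ Fekete points of a smooth closed hypersurface in $\R^{d+1}$, $d\ge2$, are compared with its equilibrium measure by converting changes of weight into drifts. The surface is shown to split into $N$ sets of equal equilibrium measure, each within distance $CN^{-1/d}$ of its own Fekete point. In particular, the discrepancy is $O(N^{-1/d})$. This proves a conjecture of Korevaar \cite{ko}, which G\"otz \cite{go} had established up to a factor $\log N$. We also identify the term of order $N^{-1/d}$ in the empirical distribution of the points, and deduce that the conjectured rate is the exact one on every such surface other than a sphere.
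\end{abstract}

\section{Introduction}

Let $\Sigma\subset\R^{d+1}$, $d\ge2$, be a compact connected $C^\infty$ hypersurface without boundary. Let $g(x)=|x|^{1-d}$ be the Newtonian kernel and $U^\lambda=g*\lambda$ the potential of a measure $\lambda$. We call $x_1,\dots,x_N\in\Sigma$ a system of {\em Fekete points} if it attains
\[
\mathcal E_N=\min_{x_1,\dots,x_N\in\Sigma}\ \sum_{i\ne j}g(x_i-x_j).
\]
For $d=2$ these are the positions of least energy of $N$ electrons on a conductor, and for $\Sigma=S^2$ finding them is Thomson's problem. The empirical distribution $\mu_N=\frac1N\sum_i\delta_{x_i}$ converges to the equilibrium measure $\sigma$, the probability measure on $\Sigma$ whose potential has a constant value $W$ on $\Sigma$ (see \cite{la}). We write $\varrho$ for the density of $\sigma$ with respect to surface measure. It is smooth and strictly positive.

The speed of convergence is usually measured by the discrepancy
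\[
D_N=\sup_B|\mu_N(B)-\sigma(B)|,
\]
where $B$ runs over the geodesic balls of $\Sigma$ (on a sphere, the caps). Early estimates are due to Sj\"ogren \cite{sj}, and Dahlberg \cite{da} showed that the points are $cN^{-1/d}$-separated. Korevaar \cite{ko} conjectured in 1996 that
\begin{equation}\label{conj}
D_N\le CN^{-1/d}.
\end{equation}
Korevaar and Monterie \cite{km} obtained this rate for the potentials at a fixed distance from $\Sigma$, and G\"otz \cite{go} proved that $D_N\le CN^{-1/d}\log N$. As far as we know, this has remained the best bound, also on $S^2$ (see \cite{bg}, \cite{mm} and the references therein).

The logarithm has a simple origin. If the weights of the points could be varied, minimality would make the potential constant. With equal weights, the classical arguments show only that the local averages of $U^{\mu_N}-W$ are $O(N^{-1/d})$. Each dyadic scale between $N^{-1/d}$ and $1$ may then contribute $N^{-1/d}$ to the discrepancy. To do better, one has to show that these local averages are almost the same at neighbouring places.

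We do this with the device by which Crisan and Xiong \cite{cx} keep the weights of a particle system equal. To reweight a measure at a rate $\psi$ of mean zero, they solve a divergence equation with source $\psi$ and let the particles drift along the solution (compare Moser \cite{mo}). A drift is a variation that Fekete points do admit. The argument has two steps.

In the first step we show that the energy of the points in a mesoscopic cube has a universal value, and that it is almost stationary under all linear maps that preserve volume. For this we deform the contents of one cube, cut them into a bounded number of pieces, and use the pieces to refill another cube.

In the second step we differentiate the energy along a drift. By the first step the short-range forces act as a scalar pressure, and this determines the potential. We obtain, for smooth $\varphi$,
\begin{equation}\label{first}
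\mu_N(\varphi)=\sigma(\varphi)+N^{-1/d}\,\sigma(\varphi\,Tq)+O\big(N^{-6/(5d)}\big),
\end{equation}
together with a corresponding estimate at every scale above $N^{-1/d}$. Here $T$ is the inverse of the operator $f\mapsto U^{f\sigma}|_\Sigma$,
\begin{equation}\label{q}
q=-\frac{1+\theta}{2}\,e_d\,\big(\varrho^\theta-\sigma(\varrho^\theta)\big),\qquad \theta=1-\frac1d,
\end{equation}
and $e_d<0$ depends only on $d$. The contributions of the scales are now summable, so the drift that carries $\sigma$ to a regularisation of $\mu_N$ has size $O(N^{-1/d})$. Its flow gives a partition (Theorem \ref{partition})
\begin{equation}\label{part}
\Sigma=A_1\cup\dots\cup A_N,\qquad \sigma(A_i)=\frac1N,\qquad A_i\subset B(x_i,CN^{-1/d}).
\end{equation}
The conjecture (\ref{conj}) follows from (\ref{part}). From (\ref{first}) we deduce that $D_N\ge cN^{-1/d}$ unless $\Sigma$ is a sphere. Both are proved in Section 6.

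Several of the tools come from the study of Coulomb and Riesz systems in Euclidean space. Equidistribution of energy by cutting and pasting is due to Alberti, Choksi and Otto \cite{aco} and, for point charges, to \cite{rs} and \cite{pr}. The treatment of linear statistics by a transport, and the need to show that the resulting anisotropic term is small, are central to the work of Lebl\'e and Serfaty \cite{ls} (see also \cite{se}, \cite{pes}). The link between bounded vector fields, bounded transport and discrepancy is discussed in \cite{st}. We do not use the results of these papers. What matters below is that all errors, logarithms included, depend on the scale under consideration and not on $N$.

\section{The potential of the Fekete points}

We work at the scale where neighbouring points are a distance of order one apart. Put $R=N^{1/d}$ and $\Sigma_R=R\Sigma$. Until Theorem \ref{partition}, $X=\{x_1,\dots,x_N\}\subset\Sigma_R$ denotes the dilated Fekete system. Let $m$ be the image of $N\sigma$ under the dilation, so that its density is $\varrho_R=\varrho(\cdot/R)$. The potential $U^m=R\,U^\sigma(\cdot/R)$ equals $w=RW$ on $\Sigma_R$, and it is Lipschitz on $\R^{d+1}$ uniformly in $N$. For a finite set $Y\subset\Sigma_R$ define
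\[
\nu_Y=\sum_{y\in Y}\delta_y-m,\qquad
[\lambda,\lambda']_k=\iint_{x\ne y}k(x,y)\,\lambda(dx)\lambda'(dy).
\]
We write $[\cdot,\cdot]_g$ when $k(x,y)=g(x-y)$. With $H(Y)=\sum_{y\ne y'}g(y-y')$, put
\[
F(Y)=[\nu_Y,\nu_Y]_g=H(Y)-2w|Y|+wN .
\]
Finally, let $\nu=\nu_X$ and $u=U^\nu$. Note that $m(u)=\nu(U^m)=0$.

Constants $c,C,C_j$ depend only on $\Sigma$ and on the constants in the hypotheses of the statement at hand. They never depend on $N$, on $X$ or on the scales $\rho,r,\ell$ used below. We assume throughout that $N$ is large, as the upper bounds we aim at are trivial for bounded $N$.

The first proposition collects estimates of a classical kind (cf. \cite{da}, \cite{km}, \cite{go}, \cite{ks}).

\begin{proposition}\label{basic}
$\left.\right.$\newline
i. $-CN\le F(X)\le-cN$.\newline
ii. $|x_i-x_j|\ge c$ for $i\ne j$, and $|u(x)|\le C(1+\dist(x,X)^{1-d})$ for $x\in\Sigma_R$.\newline
iii. If $Y\subset\Sigma_R$ and $|Y|\le2N$, then $F(Y)\ge F(X)-C\big||Y|-N\big|$.
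\end{proposition}

\begin{proof}
i. Spread each atom of $\nu$ uniformly over the unit sphere of $\R^{d+1}$ around it. Mutual energies do not increase, each sphere has energy $1$, and $U^m\ge w-C$ on each sphere. The Newtonian energy of a signed measure is nonnegative, so $0\le H(X)+N-2N(w-C)+wN$. This is the lower bound.

Next divide $\Sigma_R$ into $N$ sets $S_i$ with $m(S_i)=1$, at least $cN$ of them of diameter at most $C$. Choose independently one point in each $S_i$, with law $m|_{S_i}$. The expected value of $F$ is $-\sum_i[m|_{S_i},m|_{S_i}]_g\le-cN$.

ii. Let $U=\sum_jg(\cdot-x_j)$ and $U_i=U-g(\cdot-x_i)$. The point $x_i$ minimises $U_i$ on $\Sigma_R$. Hence
\begin{equation}\label{atpoint}
U_i(x_i)\le m(U_i)/N\le w,
\end{equation}
and on $\Sigma_R$ we have $NU\ge\sum_iU_i\ge\sum_iU_i(x_i)=H(X)\ge N(w-C)$. Thus $u\ge-C$ on $\Sigma_R$, and by the minimum principle on all of $\R^{d+1}$. In particular $U\ge w-C$ within distance $1$ of $\Sigma_R$.

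Suppose that $|x_i-x_j|\le1/2$ with $i\neq j$. The superharmonic function $U_i-g(\cdot-x_j)$ is at least $w-C$ on $\partial B(x_i,1)$, hence also at $x_i$. By (\ref{atpoint}), $g(x_i-x_j)\le C$, which proves the separation.

Fix $c_0\le1/4$ such that $X$ is $3c_0$-separated. For a suitable $C$, the function $U_i-w+C$ is harmonic and nonnegative in $B(x_i,2c_0)$, and it is at most $C$ at the centre. By Harnack's inequality $U_i\le w+C'$ on the closure of $B(x_i,c_0)$. The maximum principle now gives $U\le w+C''$ outside the balls $B(x_i,c_0)$.

iii. Let $n=|Y|$. If $n<N$, adding a point with law $m/N$ changes $F$ on average by $2w(n/N-1)\le0$. Repeating this gives $F(Y)\ge F(X)$. If $n\ge N$, averaging over the subsets of $Y$ of size $N$ gives $H(Y)\ge\frac{n(n-1)}{N(N-1)}H(X)\ge(n/N)^2H(X)$. Therefore
\[
F(Y)\ge(n/N)^2F(X)+w(n-N)^2/N\ge F(X)-C(n-N).\qedhere
\]
\end{proof}

For $1\le\rho\le CR$, a {\em bump of scale $\rho$} is a smooth function $\phi$ on $\Sigma_R$ whose support has diameter at most $C\rho$ and which satisfies $|\nabla^j\phi|\le C_j\rho^{-j}$ for all $j\ge0$. Each estimate below involves finitely many of the $C_j$. For a tangent vector field $v$ put $\dv_mv=\varrho_R^{-1}\dv(\varrho_Rv)$.

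We need two standard facts (see \cite{ta}, Chapter 7). The single layer operator $f\mapsto U^{f\sigma}|_\Sigma$ is an invertible elliptic pseudodifferential operator of order $-1$, so $T$ has order $1$. The gradient of the Green operator of $\varrho^{-1}\dv(\varrho\nabla\,\cdot)$ has order $-1$. After dilation, the symbol and kernel estimates for such operators read as follows.

\medskip
{\bf SL}: The inverse $T_R$ of $f\mapsto U^{fm}|_{\Sigma_R}$ is symmetric in $L^2(m)$, and $T_R(\varphi(\cdot/R))=R^{-1}(T\varphi)(\cdot/R)$. If $\phi$ is a bump of scale $\rho$ and $z$ is in its support, then
\[
|\nabla^jT_R\phi(x)|\le C_j\,\rho^d\,(\rho+|x-z|)^{-d-1-j}.
\]

{\bf GR}: There is an operator $\Lambda f(x)=\int\Lambda(x,y)f(y)\,m(dy)$, taking smooth functions to smooth tangent fields, such that
\[
\dv_m\Lambda f=f\ \text{ if }m(f)=0,\qquad|\nabla_y^j\Lambda(x,y)|\le C_j|x-y|^{1-d-j}.
\]

Up to sign and division by the density, $\Lambda$ is the counterpart on $\Sigma_R$ of the operator $\Lambda_\mu$ of \cite{cx}.

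Fix a finite atlas of $\Sigma$ whose parametrisations carry Lebesgue measure to $\sigma$. Any chart can be brought to this form by integrating the density in the first variable. By dilation we get uniformly bi-Lipschitz parametrisations $\Phi$ of parts of $\Sigma_R$, which carry Lebesgue measure to $m$ and satisfy $|D^j\Phi|\le C_jR^{1-j}$ for $j\ge1$. Every point lies in some chart at distance at least $cR$ from its boundary. Within a chart we identify points with their coordinates.

A {\em cell} is an intersection of at most $C$ open or closed half-spaces which lies in a chart, at distance at least $cR$ from its boundary. We write $\nu_P$ for the restriction of $\nu$ to $P$.

\begin{lemma}\label{weak}
If $\phi$ is a bump of scale $\rho$ and $P$ is a cell, then
\[
|\nu(\phi)|\le C\rho^{d-1},\qquad|\nu_P(\phi)|\le C\rho^{d-1}\log(2\rho).
\]
\end{lemma}

\begin{proof}
By Proposition \ref{basic}.ii, $\int_{B(z,s)}|u|\,dm\le Cs^d$ for $s\ge1$. Since $\nu(\phi)=m(u\,T_R\phi)$, the first bound follows from {\bf SL} by summing over dyadic annuli.

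For the second, a partition of unity allows us to work inside the chart of $P$, with $\rho/R$ small. Let $\phi_s$ be the convolution of $\phi1_P$ with a standard mollifier supported in $B(0,s)$, for $s=1,2,4,\dots$ up to $s\asymp\rho$. The last $\phi_s$ is a bump of scale $\rho$. The function $\phi1_P-\phi_1$ is $O(1)$ within distance $1$ of $\partial P$ and $O(1/\rho)$ elsewhere. By the separation of $X$, its integral is $O(\rho^{d-1})$.

A partition of unity splits $\phi_s-\phi_{2s}$ into $O((\rho/s)^{d-1})$ bumps of scale $s$ near $\partial P$, and $O((\rho/s)^d)$ other terms, each equal to $s/\rho$ times a bump of scale $s$. By the first bound, each of the $O(\log 2\rho)$ values of $s$ contributes $O(\rho^{d-1})$.
\end{proof}

\section{The local energy}

By a {\em cube} we mean a cell $Q=z_Q+[-\ell/2,\ell/2)^d$, where $\ell$ is a power of $2$ and $2\le\ell\le\sqrt R$. Its concentric double is denoted by $2Q$. We consider pairs of signed measures $\lambda,\lambda'$ on $\Sigma_R$ that satisfy the following conditions.

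\medskip
{\bf B1}: $|\lambda(\phi)|+|\lambda'(\phi)|\le C\rho^{d-1}\log(2\rho)$ for all $\rho$ and all bumps $\phi$ of scale $\rho$.

{\bf B2}: $|\lambda|+|\lambda'|\le C(m+\sum_{y\in Y}\delta_y)$ for some $c$-separated set $Y$.

\medskip\noindent
For $r\ge\ell$, a {\em kernel of range $r$} for $Q$ is a function $k$ on $2Q\times\Sigma_R$, smooth off the diagonal, such that, with $t=|x-y|$,
\[
|\nabla_x^a\nabla_y^bk(x,y)|\le C_{ab}\,\min(t,\ell)^{-a}\,t^{1-d-b}\,\min(1,r/t)\qquad(a,b\ge0).
\]
If both measures are carried by $Q$, then $k$ need only be given on $2Q\times2Q$, as it can be cut off in $y$. In that case we take $r=\ell$ and speak simply of a kernel.

\begin{lemma}\label{bil}
Assume {\bf B1+B2}. Let $\lambda$ be carried by a cube $Q$ of side $\ell$, and let $k$ be a kernel of range $r$ for $Q$.\newline
i. If $\lambda'$ is also carried by $Q$, then $|[\lambda,\lambda']_k|\le C\ell^d$.\newline
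ii. Suppose that, for some union $Z$ of at most $C$ hyperplanes of the chart, $\dist(x,Z)\le C(1+|x-y|)$ for $|\lambda|\otimes|\lambda'|$-almost all $(x,y)$. Then
\[
|[\lambda,\lambda']_k|\le C\ell^{d-1}\log^3r.
\]
\end{lemma}

Part ii applies when $\lambda$ is carried by a cell and $\lambda'$ by its complement. It also applies when $\lambda$ is carried by the unit neighbourhood of the boundary of a cell.

\begin{proof}
Write $k=k_0+\sum_{\rho=1,2,4,\dots}k_\rho$ by a smooth dyadic decomposition, with $k_0$ supported in $t\le2$ and $k_\rho$ in $\rho\le t\le4\rho$. By {\bf B2} and the local integrability of $t^{1-d}$, the points $x$ of any unit ball contribute at most $C$ to $[|\lambda|,|\lambda'|]_{|k_0|}$. So $k_0$ contributes $O(\ell^d)$ in case i and $O(\ell^{d-1})$ in case ii.

Put $s=\min(\rho,\ell)$ and split $k_\rho$ by a partition of unity in $x$ at scale $s$, with supports in $2Q$. Each piece is $\rho^{1-d}\min(1,r/\rho)$ times a function whose $x$-derivatives of order $a$ are $s^{-a}$ times bumps of scale $\rho$ in $y$. By {\bf B1}, its integral against $\lambda'(dy)$ is $\min(1,r/\rho)\log(2\rho)$ times a bump of scale $s$ in $x$. By {\bf B1} again, the piece contributes at most
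\[
C\,s^{d-1}\min(1,r/\rho)\log^2(2\rho).
\]
In case i only the scales $\rho\le C\ell$ occur, each with $O((\ell/s)^d)$ pieces. The total is at most $C\ell^d\sum_\rho\rho^{-1}\log^2(2\rho)\le C\ell^d$. In case ii only the pieces within distance $C\rho$ of $Z$ contribute, and there are $O((\ell/s)^{d-1})$ of them. The total is at most $C\ell^{d-1}\sum_\rho\min(1,r/\rho)\log^2(2\rho)\le C\ell^{d-1}\log^3r$.
\end{proof}

For an injective linear map $M:\R^d\to\R^{d+1}$, let $J(M)=(\det M^\top M)^{1/2}$ and, in coordinates, $g_M(x,y)=g(M(x-y))$. The energy of a cube $Q$ in the metric $M$ and its normalised form are
\[
E_Q(M)=[\nu_Q,\nu_Q]_{g_M},\qquad e_Q(M)=\ell^{-d}J(M)^\theta E_Q(M).
\]
The number $e_Q(M)$ depends only on $M^\top M$, and only up to a scalar factor. The derivatives of $g_M$ with respect to $M$ are kernels. So, by Lemmas \ref{weak} and \ref{bil}.i,
\begin{equation}\label{C2}
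|e_Q|+|De_Q|+|D^2e_Q|\le C\quad\text{on compact sets of injective maps.}
\end{equation}

Let $M_Q=D\Phi(z_Q)$, so that $J(M_Q)=1/\varrho_R(z_Q)$. On $2Q\times2Q$ we have $\Phi(x)-\Phi(y)=M(x,y)(x-y)$, where $M(x,y)$ is the mean of $D\Phi$ over the segment $[x,y]$. Since $|\nabla^j(M(x,y)-M_Q)|\le C_j(\ell/R)\ell^{-j}$, the difference $g(\Phi(x)-\Phi(y))-g_{M_Q}(x,y)$ is $\ell/R$ times a kernel. Hence, if $\lambda$ is carried by $Q$ and satisfies {\bf B1+B2},
\begin{equation}\label{freeze}
\big|[\lambda,\lambda]_g-[\lambda,\lambda]_{g_{M_Q}}\big|\le C\ell^{d+1}/R\le C\ell^{d-1}.
\end{equation}

To compare different metrics we use an elementary dissection.

\begin{lemma}\label{cut}
Let $A$ belong to a fixed compact subset of $SL_d(\R)$. Then $[0,\ell)^d$ can be partitioned into at most $C$ sets $P_j$, each an intersection of at most $C$ half-spaces, so that suitable translates of the sets $AP_j$ again partition $[0,\ell)^d$.
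\end{lemma}

\begin{proof}
For an elementary shear $x_a\mapsto x_a+tx_b$, reduce the new coordinate modulo $\ell$. This gives a bijection of the cube with at most $|t|+2$ pieces. Such bijections can be composed, so it suffices to write $A$ as a product of a bounded number of shears with bounded parameters. Near the identity this follows from the factorisation into lower triangular, diagonal and upper triangular matrices, and from
\[
\begin{pmatrix}a&0\\0&1/a\end{pmatrix}=
\begin{pmatrix}1&0\\-1/a&1\end{pmatrix}
\begin{pmatrix}1&a-1\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\1&1\end{pmatrix}
\begin{pmatrix}1&1/a-1\\0&1\end{pmatrix}.
\]
As $SL_d(\R)$ is connected, every compact subset lies in a finite power of a given neighbourhood of the identity.
\end{proof}

Put $\delta_\ell=\ell^{-1}\log^3\ell$. In the next statement, primed objects refer to a second Fekete system, with $N'$ points on a surface $\Sigma'$. It may coincide with the first. The constant may also depend on $\Sigma'$.

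\begin{proposition}\label{compare}
Let $Q$ and $Q'$ be cubes of the same side $\ell$ for the two systems, and let $M$ belong to a fixed compact set of injective maps. Then
\[
e_Q(M_Q)\le e_{Q'}(M)+C\delta_\ell .
\]
\end{proposition}

\begin{proof}
Let $A$ be the positive multiple of $(M_Q^\top M_Q)^{-1/2}(M^\top M)^{1/2}$ with determinant $1$. Then $e_{Q'}(M)=e_{Q'}(M_QA)$ and $J(M_QA)=J(M_Q)$. It is therefore enough to prove that
\begin{equation}\label{goal}
E_Q(M_Q)\le E_{Q'}(M_QA)+C\ell^d\delta_\ell .
\end{equation}

{\bf 1.} We construct a competitor. By Lemma \ref{cut} there are partitions $Q'=\bigcup_jP_j'$ and $Q=\bigcup_jP_j$ into cells, and affine bijections $\Psi_j:P_j'\to P_j$ with linear part $A$. Let $\lambda_j$ be the image of $\nu'_{P_j'}$ under $\Psi_j$. As $\det A=1$, it is the counting measure of a $c$-separated set minus $m|_{P_j}$. Let $\beta_j$ be the counting measure of those of its atoms that lie within distance $1$ of $\partial P_j$, and put
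\[
\lambda=\sum_j(\lambda_j-\beta_j).
\]
Let $Y$ consist of $X\setminus Q$ and the atoms of $\lambda$. Then $Y$ is $c$-separated and $\nu_Y=\nu-\nu_Q+\lambda$.

The measures $\lambda_j$ satisfy {\bf B1} by Lemma \ref{weak} for the second system. (A bump of scale larger than $\ell$ is first multiplied by a cut-off of scale $\ell$.) The measures $\beta_j$ satisfy {\bf B1} because they have $O(\rho^{d-1})$ atoms in a ball of radius $\rho\ge1$. In particular $|Y|-N=\lambda(Q)-\nu(Q)=O(\ell^{d-1}\log\ell)$. Proposition \ref{basic}.iii gives
\begin{equation}\label{diff}
-C\ell^d\delta_\ell\le F(Y)-F(X)=[\lambda,\lambda]_g-[\nu_Q,\nu_Q]_g+2[\lambda-\nu_Q,\nu-\nu_Q]_g .
\end{equation}

{\bf 2.} We estimate the last term. Choose $z\in Q$ with $\dist(z,X)\ge c$. Let $\chi$ be a bump of scale $\ell$ which equals $1$ within distance $2\operatorname{diam}(2Q)$ of $z$, and put $h(y)=(1-\chi(y))g(z-y)$. Then $k(x,y)=g(x-y)-h(y)$ is a kernel of range $\ell$ for $Q$. By Lemma \ref{bil}.ii, both $[\lambda,\nu-\nu_Q]_k$ and $[\nu_Q,\nu-\nu_Q]_k$ are $O(\ell^d\delta_\ell)$.

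The function $h$ contributes $(|Y|-N)\nu(h)$, where
\[
\nu(h)=u(z)-\int\chi(y)g(z-y)\,\nu(dy).
\]
Here $u(z)=O(1)$ by Proposition \ref{basic}.ii. In a dyadic decomposition of the integral around $z$, the innermost part is $O(1)$, and so is the part at each scale $1\le\rho\le C\ell$, by Lemma \ref{weak}. Hence $\nu(h)=O(\log\ell)$, and the last term of (\ref{diff}) is $O(\ell^d\delta_\ell)$.

{\bf 3.} By (\ref{freeze}) we may replace $g$ by $g_{M_Q}$ in the other two terms. The second then becomes $E_Q(M_Q)$. In the first, we apply Lemma \ref{bil}.ii to the pairs $(\lambda_i-\beta_i,\lambda_j-\beta_j)$ with $i\ne j$, and to the pairs $(\beta_j,\lambda_j)$ and $(\beta_j,\beta_j)$. All of them satisfy {\bf B2}. This gives
\[
[\lambda,\lambda]_{g_{M_Q}}=\sum_j[\lambda_j,\lambda_j]_{g_{M_Q}}+O(\ell^d\delta_\ell)
=\sum_j[\nu'_{P'_j},\nu'_{P'_j}]_{g_{M_QA}}+O(\ell^d\delta_\ell).
\]
By Lemma \ref{bil}.ii for the second system, the last sum equals $E_{Q'}(M_QA)+O(\ell^d\delta_\ell)$. This proves (\ref{goal}).
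\end{proof}

\begin{proposition}\label{universal}
There is a constant $e_d$, depending only on $d$, such that for every cube $Q$ of side $\ell$,
\[
|e_Q(M_Q)-e_d|\le C\delta_\ell,\qquad|De_Q(M_Q)|\le C\sqrt{\delta_\ell}.
\]
\end{proposition}

\begin{proof}
For each $\ell=2,4,8,\dots$ fix a cube $Q_\ell$ of side $\ell$ for some Fekete system on the unit sphere, and let $a_\ell=e_{Q_\ell}(M_{Q_\ell})$. Proposition \ref{compare}, applied in both directions, shows that $|e_Q(M_Q)-a_\ell|\le C\delta_\ell$ for all cubes $Q$ of side $\ell$.

Divide $Q_{2\ell}$ into $2^d$ cubes $Q$ of side $\ell$. By Lemma \ref{bil}.ii, $a_{2\ell}$ is the average of the numbers $e_Q(M_{Q_{2\ell}})$, up to $O(\delta_\ell)$. By (\ref{C2}), replacing $M_{Q_{2\ell}}$ by $M_Q$ costs $O(\ell/R)=O(1/\ell)$. Thus $|a_{2\ell}-a_\ell|\le C\delta_\ell$. So $a_\ell$ has a limit $e_d$, and $|a_\ell-e_d|\le C\delta_\ell$.

For the second bound take $Q'=Q$ and $M=M_Q\pm\varepsilon V$ in Proposition \ref{compare}, where $|V|=1$ and $0<\varepsilon\le c$. By (\ref{C2}),
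\[
\varepsilon\,|De_Q(M_Q)[V]|\le C\varepsilon^2+C\delta_\ell .
\]
It remains to let $\varepsilon$ be a small multiple of $\sqrt{\delta_\ell}$.
\end{proof}

\section{The variation along a drift}

We begin by reducing a global energy to a sum over cubes. Let $D$ be a cell which is a disjoint union of $O((r/\ell)^d)$ cubes $Q$ of side $\ell$. Let $k(x,y)$ be symmetric, vanish unless $x\in D$ or $y\in D$, and be a kernel of range $r$ for each of these cubes. Then
\[
[\nu,\nu]_k=\sum_Q\big([\nu_Q,\nu_Q]_k+[\nu_Q,\nu_D-\nu_Q]_k+2[\nu_Q,\nu-\nu_D]_k\big),
\]
and Lemmas \ref{weak} and \ref{bil}.ii give
\begin{equation}\label{local}
[\nu,\nu]_k=\sum_Q[\nu_Q,\nu_Q]_k+O(r^d\ell^{-1}\log^3r).
\end{equation}

Let $q$ be defined by (\ref{q}), with the constant $e_d$ of Proposition \ref{universal}, and put $q_R=q(\cdot/R)$. The next result takes the place of the Euler--Lagrange equation that a variation of the weights would have given.

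\begin{proposition}\label{EL}
If $\psi$ is a bump of scale $r$ with $m(\psi)=0$, then
\[
|m((u-q_R)\psi)|\le Cr^{d-1/5}.
\]
\end{proposition}

\begin{proof}
For bounded $r$ this follows from Proposition \ref{basic}.ii. So we assume that $r$ is large and, changing constants, that $r\le R$.

{\bf 1.} We convert $\psi$ into a drift. There is a tangent field $v$ with $\dv_mv=\psi$ such that $v/r$ is a (vector valued) bump of scale $r$. If $r\ge cR$, take $v=\Lambda\psi$. Otherwise the support of $\psi$ lies in a coordinate box of side $Cr$, where $\dv_m$ is the ordinary divergence. Let $\eta$ be a one-dimensional mollifier at scale $r$. Then $\psi-\eta(x_1)\int\psi\,dx_1$ is the $x_1$-derivative of $r$ times a bump, and we treat $\int\psi\,dx_1$ in the same way in the remaining variables.

The estimate to be proved is linear in $v$. Let $\ell$ be the largest power of $2$ not exceeding $\sqrt r$. After splitting $v$ into a bounded number of parts, we may assume that it is supported in a cell $D$ as in (\ref{local}).

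{\bf 2.} Let $\Theta_\varepsilon$ be the flow of $v$, and put
\[
k(x,y)=\nabla g(x-y)\cdot(v(x)-v(y)).
\]
This is a symmetric kernel of range $r$ for each cube of $D$. Since $H(\Theta_\varepsilon X)$ is minimal at $\varepsilon=0$, we have $\sum_{i\ne j}k(x_i,x_j)=0$. If $J_\varepsilon$ is the Jacobian of $\Theta_\varepsilon$ with respect to $m$, then
\[
w=U^m(\Theta_\varepsilon x)=\int g(\Theta_\varepsilon x-\Theta_\varepsilon y)J_\varepsilon(y)\,m(dy),\qquad x\in\Sigma_R.
\]
The $\varepsilon$-derivative of the integrand is $O(|x-y|^{1-d})$. So we may differentiate, and we get $\int k(x,y)\,m(dy)=-U^{\psi m}(x)$. As $m(U^{\psi m})=w\,m(\psi)=0$, it follows that
\begin{equation}\label{ward}
[\nu,\nu]_k=2\sum_iU^{\psi m}(x_i)=2m(u\psi).
\end{equation}

{\bf 3.} We evaluate the left hand side by (\ref{local}). Let $V_Q=D(v\circ\Phi)(z_Q)$. In coordinates on $2Q\times2Q$,
\[
k(x,y)=\nabla g\big(M(x,y)(x-y)\big)\cdot V(x,y)(x-y),
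\]
where $V(x,y)$ is the mean of $D(v\circ\Phi)$ over $[x,y]$. As in (\ref{freeze}), replacing $M(x,y)$ and $V(x,y)$ by $M_Q$ and $V_Q$ changes $k$ by $\ell/r$ times a kernel. Hence
\[
[\nu_Q,\nu_Q]_k=DE_Q(M_Q)[V_Q]+O(\ell^{d+1}/r).
\]
Now $E_Q=\ell^dJ^{-\theta}e_Q$ and $D\log J(M_Q)[V_Q]=\dv v(z_Q)$. By Proposition \ref{universal},
\[
DE_Q(M_Q)[V_Q]=-\theta e_d\,\ell^d\,(\varrho_R^\theta\dv v)(z_Q)+O(\ell^d\sqrt{\delta_\ell}).
\]
The sum of the main terms is a Riemann sum for a function with Lipschitz constant $O(1/r)$. Each of $\ell/r$, $\sqrt{\delta_\ell}$ and $\ell^{-1}\log^3r$ is $O(r^{-1/5})$. So (\ref{local}) and (\ref{ward}) give
\[
2m(u\psi)=-\theta e_d\,m(\varrho_R^\theta\dv v)+O(r^{d-1/5}).
\]
Finally, two integrations by parts show that
\[
\theta\,m(\varrho_R^\theta\dv v)=-(1+\theta)\,m(v\cdot\nabla\varrho_R^\theta)=(1+\theta)\,m(\varrho_R^\theta\psi).
\]
Since $m(\psi)=0$, the main term equals $2m(q_R\psi)$.
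\end{proof}

We can now improve the first bound of Lemma \ref{weak}.

\begin{proposition}\label{strong}
If $\phi$ is a bump of scale $\rho$, then
\begin{equation}\label{meso}
|\nu(\phi)-m(\phi\,T_Rq_R)|\le C\rho^{d-6/5}.
\end{equation}
In particular, $|\nu(\phi)|\le C\rho^{d-1}(\rho^{-1/5}+\rho/R)$.
\end{proposition}

\begin{proof}
Put $\psi=T_R\phi$. The left hand side of (\ref{meso}) equals $|m((u-q_R)\psi)|$, and $m(\psi)=m(\phi)/w=O(\rho^d/R)$. Fix $z$ in the support of $\phi$. For $s_k=2^k\rho$, $0\le k\le n$, choose bumps $0\le\chi_k\le1$ of scale $s_k$, equal to $1$ on $B(z,s_k)$, where $s_n\asymp R$ and $\chi_n\equiv1$. By {\bf SL},
\[
|m(\chi_k\psi)|\le|m(\psi)|+m((1-\chi_k)|\psi|)\le C\rho^d/s_k .
\]
Define $\psi_{-1}=0$ and $\psi_k=\chi_k\,\big(\psi-m(\chi_k\psi)/m(\chi_k)\big)$. By {\bf SL} again, $\psi_k-\psi_{k-1}$ is $\rho^ds_k^{-d-1}$ times a bump of scale $s_k$ with mean zero. The difference $\psi-\psi_n$ is constant, and $m(u-q_R)=0$. Proposition \ref{EL} therefore gives
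\[
|m((u-q_R)\psi)|\le C\sum_k\rho^ds_k^{-d-1}s_k^{d-1/5}\le C\rho^{d-6/5}.
\]
The last assertion follows because $T_Rq_R=R^{-1}(Tq)(\cdot/R)=O(1/R)$.
\end{proof}

\section{Existence of the Partition}

We use a drift once more, this time to move $m$ onto the points. The theorem is stated on the original surface $\Sigma$.

\begin{theorem}\label{partition}
There is a constant $C=C(\Sigma)$ with the following property. For every $N\ge2$ and every system $x_1,\dots,x_N$ of Fekete points of $\Sigma$, there is a Borel partition $A_1,\dots,A_N$ of $\Sigma$ such that
\[
\sigma(A_i)=1/N,\qquad A_i\subset B(x_i,CN^{-1/d}),\qquad i=1,\dots,N.
\]
\end{theorem}

\begin{proof}
We work on $\Sigma_R$. Let $\eta\ge0$ be a smooth radial function on $\R^{d+1}$, supported in the unit ball, with $\eta(0)>0$. For $L\ge1$ put
\[
Z(y)=\int\eta\Big(\frac{x-y}L\Big)m(dx),\qquad
\eta_i(x)=\frac1{Z(x_i)}\eta\Big(\frac{x-x_i}L\Big),\qquad f=\sum_i\eta_i .
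\]
Writing $\Sigma_R$ as a graph over its tangent plane at $y$, we find that $Z(y)=c_\eta L^d\varrho_R(y)(1+O(L/R))$. By Lemma \ref{weak}, $\sum_i\eta((x-x_i)/L)=Z(x)+O(L^{d-1})$. Hence $f=1+O(1/L+L/R)$. We fix $L$ so that $|f-1|\le1/2$ for all large $N$.

Since $\eta$ is even, the same graph representation gives $\int(x-x_i)\eta_i(x)\,m(dx)=O(1/R)$. By Taylor's formula, $m(\phi\eta_i)-\phi(x_i)=O(\rho^{-2})$ for every bump $\phi$ of scale $\rho$. This difference vanishes for all but $O(\rho^d)$ indices $i$. So Proposition \ref{strong} yields
\begin{equation}\label{fbound}
|m(\phi\,(f-1))|\le C\rho^{d-1}(\rho^{-1/5}+\rho/R).
\end{equation}

Let $\xi=\Lambda(f-1)$. As $m(f)=N$, we have $\dv_m\xi=f-1$. Fix $x$ and decompose $\Lambda(x,\cdot)$ dyadically around $x$. By {\bf GR}, the part supported in $B(x,2)$ contributes $O(1)$ to $\xi(x)$, and the part at scale $\rho$ is $\rho^{1-d}$ times a bump. By (\ref{fbound}),
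\[
|\xi(x)|\le C+C\sum_{\rho=2^k\le CR}(\rho^{-1/5}+\rho/R)\le C.
\]

For $0\le t\le1$ put $f_t=1+t(f-1)\ge1/2$ and $b_t=-\xi/f_t$. Then $\partial_tf_t+\dv_m(f_tb_t)=0$. The time-one map $\Theta$ of the smooth drift $b_t$ therefore carries $m$ to $fm$, and it moves every point by at most $C$.

The sets $\{\eta_i>0\}$ generate a finite partition of $\Sigma_R$. Divide each member $G$ of this partition into pieces $G_i$ of $fm$-measure $\int_G\eta_i\,dm$, using only the indices $i$ with $G\subset\{\eta_i>0\}$. This is possible since $fm$ has no atoms. The set $S_i=\bigcup_GG_i$ has $fm$-measure $1$ and lies in $B(x_i,L)$. The sets $A_i=R^{-1}\Theta^{-1}(S_i)$ have the required properties.
\end{proof}

Since $\sigma(A_i)=1/N$, the order $N^{-1/d}$ in Theorem \ref{partition} cannot be improved on any surface.

\section{Rates of convergence and final remarks}

For $B\subset\Sigma$, let $\partial_\varepsilon B$ be the set of points of $\Sigma$ within distance $\varepsilon$ of both $B$ and $\Sigma\setminus B$. We say that a Borel set $B$ is {\em $K$-regular} if $\sigma(\partial_\varepsilon B)\le K\varepsilon$ for all $\varepsilon>0$ (cf. \cite{sj}, \cite{go}).

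\begin{theorem}\label{korevaar}
There is a constant $C=C(\Sigma)$ such that, for every Fekete system and every $K$-regular set $B$,
\[
|\mu_N(B)-\sigma(B)|\le CKN^{-1/d}.
\]
In particular, Korevaar's conjecture (\ref{conj}) holds.
\end{theorem}

\begin{proof}
With the partition of Theorem \ref{partition},
\[
\mu_N(B)-\sigma(B)=\sum_i\int_{A_i}(1_B(x_i)-1_B(x))\,\sigma(dx).
\]
The integrand vanishes outside $\partial_\varepsilon B$, where $\varepsilon=CN^{-1/d}$. Geodesic balls are $K$-regular with $K=K(\Sigma)$. Indeed, a geodesic annulus is covered by the image of a Euclidean annulus of the same radii under the exponential map, whose Jacobian is bounded.
\end{proof}

\begin{theorem}\label{sharp}
$\left.\right.$\newline
i. The constant $e_d$ is negative, and
\[
\mathcal E_N=WN^2+e_d\,\sigma(\varrho^\theta)\,N^{2-1/d}+O\big(N^{2-3/(2d)}\log^3N\big).
\]
ii. The expansion (\ref{first}) holds for every $\varphi\in C^\infty(\Sigma)$.\newline
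iii. If $\Sigma$ is not a round sphere, then $cN^{-1/d}\le D_N\le CN^{-1/d}$ for all large $N$.
\end{theorem}

\begin{proof}
i. Let $\ell$ be the largest power of $2$ not exceeding $\sqrt R$. Take a partition of unity on $\Sigma_R$ consisting of a bounded number of bumps $\chi$ of scale $R$, each supported in a cell that is a union of cubes of side $\ell$. Apply (\ref{local}) with $r=R$ to the kernels $k=\frac12(\chi(x)+\chi(y))g(x-y)$, whose sum is $g$. As in (\ref{freeze}), and then by Proposition \ref{universal},
\[
[\nu_Q,\nu_Q]_k=\chi(z_Q)E_Q(M_Q)+O(\ell^{d-1})=e_d\,\ell^d(\chi\varrho_R^\theta)(z_Q)+O(\ell^d\delta_\ell).
\]
Summing, we get $F(X)=e_d\,\sigma(\varrho^\theta)N+O(NR^{-1/2}\log^3R)$. Proposition \ref{basic}.i shows that $e_d<0$. The expansion follows from $\mathcal E_N=R^{d-1}(wN+F(X))$.

ii. Apply (\ref{meso}) to $\varphi(\cdot/R)$, which is a bump of scale $R$, and divide by $N$.

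iii. By a theorem of Reichel \cite{re}, a bounded $C^{2,\alpha}$ domain with connected exterior whose equilibrium measure has constant density is a ball. So $\varrho$ is not constant. As $e_d\ne0$, we have $q\not\equiv0$, and hence $Tq(z)\ne0$ at some point $z$. Let $0\le\varphi\le1$ be a smooth nonincreasing function of the geodesic distance to $z$, with $\varphi(z)=1$ and with support so small that $\sigma(\varphi\,Tq)\ne0$. The sets $\{\varphi>t\}$, $0<t<1$, are geodesic balls. Therefore $D_N\ge|\mu_N(\varphi)-\sigma(\varphi)|$, and part ii gives the lower bound.
\end{proof}

On spheres, the order of the second term in part i is known from \cite{ks}. The corresponding expansion for Riesz gases in $\R^d$ is due to Petrache and Serfaty \cite{ps}.

\begin{remark}
Take $\varphi=g(x-\cdot)$ in (\ref{first}), with $x\notin\Sigma$. Then $N^{1/d}(U^{\mu_N}-U^\sigma)$ converges off $\Sigma$ to the harmonic extension of $q$ that vanishes at infinity. So the rate $N^{-1/d}$ of Korevaar and Monterie \cite{km} cannot be improved on any smooth conductor other than a ball. On the ball $q=0$, and it improves to $N^{-6/(5d)}$.
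\end{remark}

On the sphere we do not claim that $N^{-1/d}$ is the exact order of the cap discrepancy. The general lower bound there is Beck's $N^{-1/2-1/(2d)}$ (see \cite{bg}). We have not tried to optimise the exponent $1/5$ or the smoothness required of $\Sigma$.

\end{document}
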